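\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title[Global rigidity with center of any dimension]{Global rigidity for partially hyperbolic abelian actions on nilmanifolds with center of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global rigidity theorem for higher rank $\Z^k$-actions on nilmanifolds that contain a single partially hyperbolic element. The step of the nilmanifold and the dimension of the center are arbitrary, and nothing is assumed about bunching, center exponents, dynamical coherence or accessibility. We assume that the linearization is semisimple, that the neutral subalgebra of the element is central and lies in the derived subalgebra, and that the strong leaves are polynomially distorted. If the action preserves a probability measure of full support, then it is $C^\infty$-conjugate to an affine action. This gives a non-perturbative centralizer rigidity theorem. The proof rests on two topological results: an accessibility theorem, and a nonlinear version of Green's minimality criterion for nilflows.
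\end{abstract}

\maketitle

\section{Introduction}

A higher rank $\Z^k$-action on a nilmanifold with one Anosov element is smoothly conjugate to an affine action. The conjugacy comes from the theorems of Franks and Manning \cite{Fr,Ma}. Its smoothness is due to Rodriguez Hertz and Wang \cite{RHW}, following Fisher, Kalinin and Spatzier \cite{FKS}. There is no Franks--Manning theorem for partially hyperbolic maps, so in that setting even the topological conjugacy must be extracted from the higher rank assumption.

Sandfeldt \cite{S} asked which partially hyperbolic $\Z^k$-actions on nilmanifolds are affine, and proved the first global theorem that needs only one partially hyperbolic element. It concerns $2$-step nilmanifolds with $1$-dimensional derived group, and an element with $1$-dimensional center and quasi-isometric strong foliations. The proof depends on the center leaves being circles. It uses rotation numbers, differentiability of holonomies, and the classification of measures of maximal entropy for circle fibers.

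These tools are lost when the center has dimension two or more. A priori the center may then carry hyperbolic dynamics of its own, and holonomies are only H\"older. The rigidity theorems known to us that allow such a center are of two kinds. Some are perturbative, as in \cite{DK,VW}. The others assume many partially hyperbolic elements together with conformality or bunching conditions, as in the work of Damjanovi\'c and Xu \cite{DX} and of Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX}. This leaves the following problem.
\begin{center}
\textit{Can one partially hyperbolic element force rigidity when its center is large?}
\end{center}
We show that it can, with no hypothesis on the dynamics along the center.

\subsection{Global rigidity}

Let $G$ be a simply connected nilpotent Lie group with Lie algebra $\g$, let $\Gamma\le G$ be a lattice, and let $X=\Gamma\backslash G$. A map of $X$ is \textbf{affine} if it is an automorphism followed by a right translation. A \textbf{linearization} of a smooth action $\alpha$ of $\Z^k$ on $X$ is a homomorphism $\rho:\Z^k\to{\rm Aut}(X)$ such that each $\alpha^n$ is homotopic to $\rho^n$. It is \textbf{semisimple} if each $\rho^n$ is diagonalizable on $\g\otimes\mathbb C$. It is \textbf{higher rank} if no finite index subgroup of $\Z^k$ acts through a cyclic group on a nontrivial quotient of the base torus $G/[G,G]\Gamma$.

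A foliation $W$ of $X$ is \textbf{polynomially distorted} if there is $C$ such that
\[
d_W(x,y)\le C(1+d(x,y))^C
\]
for all $x,y$ on one leaf of the lift of $W$ to $G$. Quasi-isometric foliations have this property, and so do the strong foliations of affine maps in every step.

\begin{mainTheorem}\label{A}
Let $\alpha$ be a $C^\infty$ action of $\Z^k$ on $X$ with a semisimple higher rank linearization $\rho$. Suppose that $f=\alpha^{n_0}$ is partially hyperbolic. Let $\g^c\subset\g$ be the sum of the eigenspaces of $L=\rho^{n_0}$ for the eigenvalues of modulus one. Assume that
\begin{enumerate}[label=(\roman*)]
\item $\g^c$ is central in $\g$, $\g^c\subset[\g,\g]$, and $\dim E^c=\dim\g^c$;
\item the foliations $W^s$ and $W^u$ of $f$ are polynomially distorted;
\item $\alpha$ preserves a probability measure of full support.
\end{enumerate}
Then $\alpha$ is $C^\infty$-conjugate to an affine action.

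Condition (iii) follows from the others if $f$ preserves a volume form. It also follows if the joint neutral subalgebra $\g^0$ of $\rho$ lies in $[\g^\chi,\g^{-\chi}]$ for a single coarse exponent $\chi$, and in particular if $\dim\g^0\le1$.
\end{mainTheorem}

The spaces $\g^0$ and $\g^\chi$ are defined in Section \ref{sec:exp}.

\begin{remark}
If $G$ is $2$-step, the algebraic part of (i) says only that $L$ is hyperbolic on the base torus. We do not require $\g^c$ to be rational, so the center leaves of the model need not be compact. Nor do we require $\g^c=\g^0$.
\end{remark}

\begin{remark}
Here are two families of models. Let $K_0$ be a totally real field of degree $m\ge2$, and let $K=K_0(\sqrt D)$ be a totally real quadratic extension. The bracket $[a,b]=(a\bar b-\bar ab)/\sqrt D$ makes $K\oplus K_0$ a rational $2$-step Lie algebra. The units of relative norm one give a higher rank $\Z^m$-action with $m$-dimensional center. Each pair $\pm\chi$ generates only a line in this center.

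For higher step, let $\Z^{d-1}\subset{\rm SL}(d,\Z)$, $d\ge3$, be a group of units of a totally real field of degree $d$. Let it act on the free $d$-step nilpotent Lie algebra over $\R^d$. For generic $n_0$, the space $\g^c$ is the multilinear part of the last layer, and has dimension $(d-1)!$.
\end{remark}

\begin{remark}
Theorem \ref{A} contains the semisimple case of the global rigidity theorem of \cite{S}. It does not cover Jordan blocks, which \cite{S} allows. It also does not cover neutral directions that are non-central or that survive in the base torus. We do not know whether (iii) can always be omitted. The same assumption appears in the work of Margulis and Qian on lattice actions \cite{MQ}.
\end{remark}

\subsection{Application to centralizer rigidity}

Let $Z^\infty(f)$ be the centralizer of $f$ in ${\rm Diff}^\infty(X)$. Damjanovi\'c, Wilkinson and Xu \cite{DWX} proposed that a perturbation of an affine map with a large centralizer should itself be affine. For Heisenberg nilmanifolds this is proved in \cite{S}. Theorem \ref{A} gives a global statement for conservative maps, with torus fibers of any dimension.

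\begin{mainTheorem}\label{B}
Let $G$ be non-abelian and $2$-step. Let $L\in{\rm Aut}(X)$ be hyperbolic and irreducible on the base torus, with all eigenvalues on $[\g,\g]$ of modulus one. Let $f\in{\rm Diff}^\infty(X)$ be volume preserving, partially hyperbolic and homotopic to $L$. Assume that $\dim E^c=\dim[\g,\g]$ and that $W^s,W^u$ are polynomially distorted. Then $Z^\infty(f)$ acts on $H_1(X,\R)$ through a virtually cyclic group, or $f$ is $C^\infty$-conjugate to an affine map.
\end{mainTheorem}

By Remark \ref{rem:open}, this applies to every volume preserving $f$ that is $C^1$-close to $L$.

\subsection{Accessibility and minimality}

The first ingredient concerns a single map.

\begin{theorem}\label{thm:acc}
Let $f\in{\rm Diff}^\infty(X)$ be partially hyperbolic and homotopic to a semisimple automorphism $L$. If (i) and (ii) of Theorem \ref{A} hold, then $f$ is accessible.
\end{theorem}

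Results of this type for $1$-dimensional center are in \cite{HP,S}. In fact we construct a transitive group $\cP$ of homeomorphisms that move points along $su$-paths. The second ingredient is Theorem \ref{thm:green}: a path connected normal subgroup of $\cP$ acts minimally on $X$ as soon as it acts minimally on the base torus. For one-parameter groups of translations, the corresponding criterion is Green's theorem \cite{AGH}. Theorem \ref{thm:green} turns the higher rank assumption, which only concerns $\pi_1X$, into a dynamical property of $\alpha$.

\subsection{Description of proofs}

\subsubsection*{Step 1} Following \cite{S}, we use a Franks semiconjugacy $\Phi$ to parametrize the strong leaves and to define $\cP$. A leg of size $t$ drifts from its linear model by only $O(\log t)$. So a family of $su$-paths with exactly $\dim G$ parameters sweeps out the universal cover with degree one. Degree arguments for accessibility were used by Burns and Wilkinson \cite{BW}; here the degree is computed at infinity.

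\subsubsection*{Step 2} The minimal sets of a normal subgroup of $\cP$ form a homogeneous partition of $X$. We show that the partition is trivial with a Leray spectral sequence, in the spirit of Borel and Serre's theorem on fiberings of Euclidean space \cite{BS}. The partition is not known to be a fibration. The degree one family of Step 1 replaces local triviality.

\subsubsection*{Step 3} By Step 2 and an argument of Brin \cite{Br}, the action is transitive along Weyl chamber walls. An argument of Spatzier and Vinhage \cite{SV} then shows that two opposite coarse groups generate a Lie group; see also \cite{VW,DSVX} for this use of path groups and of the Gleason--Palais theorem. Inside these Lie groups we find subgroups on which $\Z^k$ acts isometrically. A second use of the degree argument shows that these subgroups already fill the fibers of $\Phi$. This leaves no room for hyperbolicity in the fibers. It follows that $\cP$ acts through a simply transitive nilpotent Lie group, which gives a bi-H\"older conjugacy. The regularity theorem of \cite{S} shows that it is smooth.

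\subsection{Outline of paper}

Section \ref{sec:back} fixes notation and states the main results we quote. Sections \ref{sec:strong} and \ref{sec:path} contain Step 1, and Section \ref{sec:green} contains Step 2. Step 3 occupies Sections \ref{sec:neutral} and \ref{sec:alg}. Theorems \ref{A} and \ref{B} are deduced in Section \ref{sec:main}.

\section{Background and definitions}\label{sec:back}

\subsection{Partially hyperbolic diffeomorphisms}

We call $f$ \textbf{partially hyperbolic} if it has a dominated splitting $TX=E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. It is \textbf{absolutely} partially hyperbolic if the rates on the three bundles are separated by constants that do not depend on the point. It is \textbf{accessible} if any two points are joined by a path made of finitely many arcs in leaves of $W^s$ and $W^u$.

A diffeomorphism commuting with $f$ preserves the splitting, and so preserves $W^s$ and $W^u$. These foliations are H\"older \cite{PSW}: if $y\in W^s(x)$, $d_s(x,y)\le1$ and $x'$ is close to $x$, then $W^s(x')$ contains a point within $Cd(x,x')^\theta$ of $y$. We use the same symbols for the lifted foliations on $G$. Metrics on Lie groups are left invariant.

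\begin{theorem}[Sandfeldt {\cite[Theorem 1.2]{S}}]\label{thm:reg}
Let $H$ be a bi-H\"older conjugacy between a $C^\infty$ action $\alpha$ of $\Z^k$ on a nilmanifold and a higher rank affine action $\alpha_0$. Suppose that $\alpha^{n_0}$ is absolutely partially hyperbolic and accessible, and that its center has the same dimension as the center of $\alpha_0^{n_0}$. Then $H$ is a $C^\infty$ diffeomorphism.
\end{theorem}

\subsection{Exponents of the linearization}\label{sec:exp}

Since $\rho$ is semisimple, there are a decomposition $\g=\bigoplus\g^\lambda$, indexed by linear functionals $\lambda$ on $\R^k$, and an inner product such that
\begin{equation}\label{eq:weights}
\|\rho^n\xi\|=e^{\lambda(n)}\|\xi\|\quad(\xi\in\g^\lambda),\qquad[\g^\lambda,\g^{\lambda'}]\subset\g^{\lambda+\lambda'}.
\end{equation}
Let $\g^s,\g^c,\g^u$ be the sums of the $\g^\lambda$ with $\lambda(n_0)$ negative, zero and positive. The \textbf{joint neutral subalgebra} is $\g^0\subset\g^c$.

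A \textbf{coarse exponent} $\chi$ is a class of positively proportional nonzero exponents, and $\g^\chi=\bigoplus_{\lambda\in\chi}\g^\lambda$. Let $\Delta$ be the set of coarse exponents that do not vanish at $n_0$. We put $\g^{-\chi}=0$ if $-\chi$ does not occur. Capital letters denote the corresponding subgroups, $G^{(j)}$ is the lower central series, and $|g|=\|\log g\|$.

Suppose that a nilpotent Lie algebra is a direct sum of subalgebras, and that each term of its lower central series is the sum of its intersections with them. By induction on the step, multiplying the corresponding groups in any fixed order gives a polynomial bijection with polynomial inverse. This applies whenever the subalgebras are sums of weight spaces. In particular
\begin{equation}\label{eq:coords}
G=\Big(\prod_{\chi\in\Delta}G^\chi\Big)G^c
\end{equation}
with unique and polynomial coordinates. The same holds in every connected $\rho$-invariant subgroup.

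The next lemma is a form of \cite[Lemma 2.2]{S}.

\begin{lemma}\label{lem:HR}
Let $\rho$ be higher rank, $\g^c\subset[\g,\g]$ and $\chi\in\Delta$. Let $\ell:G\to\R$ be a homomorphism with $\ell(\Gamma)\subset\Z$. If $\ell$ vanishes on $G^\eta$ for all $\eta\in\Delta\setminus\{\pm\chi\}$, then $\ell=0$.
\end{lemma}

\begin{proof}
These $\ell$ form the character group of a $\rho$-invariant quotient of the base torus. All exponents on this quotient are multiples of one functional $\lambda$. Suppose that the quotient is nontrivial. By \eqref{eq:weights}, $\lambda$ defines a proper homomorphism to $\R$ on the image of $\Z^k$, which is a discrete group of integer matrices. So the image is virtually cyclic, a contradiction.
\end{proof}

\subsection{A Lie criterion}

\begin{theorem}[Gleason--Palais {\cite[\S7]{GP}}]\label{thm:GP}
Let $S$ be a path connected topological group that admits a continuous injection into a Euclidean space. Then the path components of the open subsets of $S$ generate a finer topology in which $S$ is a connected Lie group.
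\end{theorem}

In this situation we say simply that $S$ \textbf{is a Lie group}. Continuous automorphisms of $S$, and continuous homomorphisms from Lie groups to $S$, remain continuous in the finer topology.

\section{Coordinates on the strong leaves}\label{sec:strong}

In Sections \ref{sec:strong}--\ref{sec:green} we assume only that $\rho$ is semisimple and that (i) and (ii) hold. In particular $k=1$ is allowed. The present section adapts \cite[\S\S3--4]{S} to arbitrary step.

For each $n$, fix a lift $\tilde\alpha^n$ to $G$ with $\tilde\alpha^n(\gamma x)=\rho^n(\gamma)\tilde\alpha^n(x)$ for $\gamma\in\Gamma$. These lifts need not commute. Put $F=\tilde\alpha^{n_0}$ and $\bar G=G/G^0$. We identify $G^s$ and $G^u$ with their images in $\bar G$.

\begin{lemma}\label{lem:Phi}
There are a locally H\"older map $\Phi:G\to\bar G$ and central elements $c_n\in G$ such that
\[
\Phi(\gamma x)=\gamma\Phi(x),\qquad\Phi(\tilde\alpha^nx)=c_n\,\rho^n(\Phi(x))\qquad(\gamma\in\Gamma,\ n\in\Z^k).
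\]
\end{lemma}

\begin{proof}
Choose $n_1$ outside the kernels of all nonzero exponents. Then $A=\rho^{n_1}$ is hyperbolic on $\bar G$. Write $F_1=\tilde\alpha^{n_1}$ as $F_1(x)=A(x)u(x)$ with $u:X\to G$. A $\Gamma$-equivariant map has the form $\Phi(x)=x\varphi(x)$ with $\varphi:X\to\bar G$. The equation $\Phi F_1=A\Phi$ then reads $A\varphi=u\cdot(\varphi\circ F_1)$. We solve it successively modulo the terms of the lower central series of $\bar G$. Each step is a vector valued equation $A\psi-\psi\circ F_1=u'$ with $u'$ H\"older. By hyperbolicity it has a unique continuous solution, given by geometric series, and this solution is H\"older. So $\Phi$ exists and is unique.

The maps $\tilde\alpha^nF_1$ and $F_1\tilde\alpha^n$ lift the same diffeomorphism and induce the same automorphism of $\Gamma$. Hence they differ by a central element of $\Gamma$. It follows that $\Phi'=\rho^{-n}\Phi\tilde\alpha^n$ is $\Gamma$-equivariant and satisfies $\Phi'F_1=z\,A\Phi'$ with $z\in Z(G)$. Choose $c\in Z(G)/G^0$ with $cz=A(c)$. Then $c\Phi'$ solves the same equation as $\Phi$, so $c\Phi'=\Phi$.
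\end{proof}

Lift $\varphi$ continuously to $G$. This gives a continuous $\Gamma$-equivariant map $h:G\to G$ that covers $\Phi$ and is at bounded distance from the identity. It satisfies
\begin{equation}\label{eq:beta}
h(Fx)=c_{n_0}\,L(h(x))\exp\beta(x)
\end{equation}
for a continuous function $\beta:X\to\g^0$. Write $\Phi_x(y)=\Phi(x)^{-1}\Phi(y)$.

\begin{lemma}\label{lem:flows}
For $\sigma=s,u$ and $x\in G$, the map $\Phi_x$ is a homeomorphism from $W^\sigma(x)$ onto $G^\sigma$. Its inverse $v\mapsto x*v$ defines a right action of $G^\sigma$ on $G$ that commutes with $\Gamma$. This action is uniformly locally H\"older in $(x,v)$ for bounded $v$, and
\begin{equation}\label{eq:equiv}
\Phi(x*v)=\Phi(x)v,\qquad\tilde\alpha^n(x*v)=\tilde\alpha^n(x)*\rho^n(v).
\end{equation}
\end{lemma}

\begin{proof}
We treat $\sigma=s$. We have $\Phi_{Fx}(Fy)=L\Phi_x(y)$. So for $y\in W^s(x)$ we get $L^j\Phi_x(y)\to e$, which means that $\Phi_x(y)\in G^s$.

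Suppose that $y,y'\in W^s(x)$ and $\Phi(y)=\Phi(y')$. Then $h(F^{-j}y')=h(F^{-j}y)\exp\xi_j$ with $\xi_j\in\g^0$. Since $L$ is an isometry of $\g^0$, equation \eqref{eq:beta} gives $\|\xi_j\|=O(j)$. Hence $d(F^{-j}y,F^{-j}y')=O(j)$. By (ii) the leaf distance grows at most polynomially, so $y=y'$. Thus $\Phi_x$ is injective on $W^s(x)$, and $\dim E^s\le\dim\g^s$ by invariance of domain. Likewise $\dim E^u\le\dim\g^u$. By (i) both are equalities.

Fix $K>\sup\|Df^{\pm1}\|$. By injectivity and compactness of $X$ there is $c>0$ such that
\begin{equation}\label{eq:lower}
|\Phi_x(y)|\ge c\quad\text{whenever }1\le d_s(x,y)\le K.
\end{equation}
The image of the open unit ball of $W^s(x)$ is open. By \eqref{eq:lower}, its intersection with $\{|v|<c\}$ is also closed in that set. So it contains that set. Now $\Phi_x(W^s(x))=L^{-j}\Phi_{F^jx}(W^s(F^jx))$ for all $j$, which gives surjectivity. The action property, the commutation with $\Gamma$ and \eqref{eq:equiv} follow from Lemma \ref{lem:Phi}.

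If $0<d_s(x,y)=r<1$, then $O(1+\log(1/r))$ backward iterates bring the leaf distance into $[1,K]$. So \eqref{eq:lower} gives
\begin{equation}\label{eq:holder}
d_s(x,x*v)\le C|v|^\theta\qquad(|v|<c).
\end{equation}
This is H\"older continuity in $v$. Next let $|v|<c$ and let $x'$ be close to $x$. Choose $y'\in W^s(x')$ within $Cd(x,x')^\theta$ of $x*v$. Since $\Phi$ is H\"older, $v'=\Phi_{x'}(y')$ is within a power of $d(x,x')$ of $v$. By \eqref{eq:holder}, $x'*v=y'*(v'^{-1}v)$ is within a power of $d(x,x')$ of $y'$. This is H\"older continuity in $x$. Finally, a bounded $v$ is a product of boundedly many small elements.
\end{proof}

\begin{remark}\label{rem:open}
Conversely, \eqref{eq:lower} implies that $W^s$ is polynomially distorted. Indeed, a pair at leaf distance $R\ge1$ needs at least $\log_KR-1$ forward iterates to reach $[1,K]$. So $|\Phi_x(y)|\ge c'R^a$ for some $c',a>0$, while $|\Phi_x(y)|$ is bounded by a polynomial in $d(x,y)$. When $k=1$, both $\Phi$ and the local strong leaves vary continuously with $f$ in the $C^1$ topology. So \eqref{eq:lower} persists, and the conjunction of (i) and (ii) is a $C^1$-open condition on $f$.
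\end{remark}

\section{Action of the path group}\label{sec:path}

\subsection{The path group and its defect}

The homeomorphisms of $G$ that commute with $\Gamma$ form a topological group under uniform convergence. We let them act on the right.

\begin{definition}
The \textbf{path group} $\cP$ is the subgroup of the product of this group with $G$ generated by the pairs $(x\mapsto x*v,\ v)$, where $v\in G^\chi$ and $\chi\in\Delta$. We write $x*w$ for the action of $w\in\cP$ on $G$ or on $X$, and $\Pi:\cP\to G$ for the second projection. We regard each $G^\chi$, $\chi\in\Delta$, as a subgroup of $\cP$.
\end{definition}

The group $\cP$ is path connected. By \eqref{eq:equiv}, $\rho$ extends to an action on $\cP$ by continuous automorphisms, $\Pi$ is equivariant, and
\begin{equation}\label{eq:P}
\Phi(x*w)=\Phi(x)\Pi(w),\qquad\tilde\alpha^n(x*w)=\tilde\alpha^n(x)*\rho^n(w).
\end{equation}
The second identity holds for every lift of $\alpha^n$, because $\cP$ commutes with $\Gamma$.

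Define $b(x,w)\in\g^0$ and the \textbf{defect} $\delta(w)$ by
\[
h(x*w)=h(x)\Pi(w)\exp b(x,w),\qquad\delta(w)=\sup_{x\in X}\|b(x,w)\|.
\]
Since $G^0$ is central, $b$ is an additive cocycle. By \eqref{eq:beta},
\[
b(Fx,Lw)=Lb(x,w)+\beta(x*w)-\beta(x).
\]
So $\delta$ is continuous, symmetric and subadditive, and $\delta(L^{\pm1}w)\le\delta(w)+C$. An element $v\in G^\chi$ is brought into the unit ball by $O(\log(2+|v|))$ iterates of $L$ or of $L^{-1}$. Therefore
\begin{equation}\label{eq:log}
\delta(v)\le C\log(2+|v|).
\end{equation}

\subsection{A family of paths of degree one}

A continuous curve $\zeta:\R\to\cP$ is \textbf{admissible} for $z\in\g^c$ if
\[
\zeta(0)=1,\qquad\Pi(\zeta(t))=\exp(tz),\qquad\delta(\zeta(t))\le C\log(2+|t|).
\]
By (i), $\g^c$ has a basis $z_i=[a_i,b_i]$, $1\le i\le m$, where $a_i$ and $b_i$ are weight vectors in $\g^s\oplus\g^u$. We may assume that $z_1,\dots,z_{m_0}$ is a basis of $\g^0$. For $i\le m_0$ the weights of $a_i$ and $b_i$ are opposite. Since $z_i$ is central, \eqref{eq:log} shows that the commutator
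\begin{equation}\label{eq:comm}
t\mapsto[\exp(ta_i),\exp b_i]\in\cP
\end{equation}
is admissible for $z_i$.

Given any admissible curves $\zeta_i$ for the $z_i$, use \eqref{eq:coords} to define a continuous map $s:G\to\cP$ by
\[
s\Big(\prod_\chi v_\chi\cdot\exp\sum_it_iz_i\Big)=\prod_\chi v_\chi\cdot\zeta_1(t_1)\cdots\zeta_m(t_m).
\]

\begin{lemma}\label{lem:degree}
For every $x\in G$, the map $\Psi_x:G\to G$, $\Psi_x(g)=x*s(g)$, is proper and has degree one. Consequently $\cP$ is transitive on $G$, the map $\Phi$ is open, and
\begin{equation}\label{eq:fiber}
\Phi^{-1}(\Phi(x))=\{x*\zeta_1(t_1)\cdots\zeta_{m_0}(t_{m_0}):t\in\R^{m_0}\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Pi(s(g))=g$. Since the coordinates are polynomial, $\delta(s(g))\le C\log(2+|g|)$. Also
\[
\log\big(h(x)^{-1}h(\Psi_x(g))\big)=\log g+b(x,s(g)).
\]
The last term is $o(|g|)$, so scaling it to zero is a proper homotopy. Thus $h\circ\Psi_x$ is proper of degree one. The same holds for $h$, and hence for $\Psi_x$. In particular $\Psi_x$ is onto. The identity $\Phi(\Psi_x(g))=\Phi(x)g$ now gives \eqref{eq:fiber}. Together with $\Psi_x(e)=x$, it also shows that $\Phi$ is open.
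\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acc}]
Apply Lemma \ref{lem:degree} to the $\Z$-action generated by $f$. The points $x$ and $x*w$ are always joined by an $su$-path.
\end{proof}

\section{Minimality of normal subgroups}\label{sec:green}

\begin{theorem}\label{thm:green}
Let $N$ be a path connected normal subgroup of $\cP$. Suppose that no nonzero homomorphism $\ell:G\to\R$ with $\ell(\Gamma)\subset\Z$ vanishes on $\Pi(N)$. Then $N$ acts minimally on $X$.
\end{theorem}

We use sheaf cohomology with compact supports and rational coefficients. For a continuous map $\pi$ of locally compact Hausdorff spaces we need three standard facts \cite[\S\S2.5--2.6]{KS}. The stalks of $R^q\pi_!\Q$ are the groups $H_c^q$ of the fibers. The formation of $R^q\pi_!\Q$ commutes with base change. There is a Leray spectral sequence from $H_c^p(R^q\pi_!\Q)$ to the groups $H_c^{p+q}$ of the source.

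\subsection{The space of minimal sets}

Fix $s$ as in Section \ref{sec:path}. Since $N$ is normal, $\cP$ permutes the $N$-minimal subsets of $X$. Since $\cP$ is transitive, these sets partition $X$. Let $K(x)$ be the one that contains $x$.

This equivalence relation is closed. Indeed, let $x_j\to x$, $y_j\to y$ and $y_j\in K(x_j)$. By Lemma \ref{lem:degree} we can write $x_j=x*s(g_j)$ with $g_j$ bounded, and we may assume that $g_j\to g$. Then $x*s(g)=x$. Also $y_j*s(g_j)^{-1}\in K(x)$, so $y\in K(x)*s(g)=K(x)$.

The quotient $Y$ is therefore a compact metrizable space, on which $\cP$ acts continuously. Let $\pi:G\to X\to Y$ be the projection. Its fibers are all homeomorphic. Their compactly supported cohomology is not zero, because $H_c^*(G)\ne0$. Let $q$ be the least degree in which it is not zero, and let $\cH\to Y$ be the \'etal\'e space of $R^q\pi_!\Q$. Our goal is to prove that $q=\dim G$.

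An element of $\cP$ maps fibers of $\pi$ homeomorphically onto fibers, so $\cP$ acts on $\cH$. Let $T$ be locally compact and Hausdorff, and let $w:T\to\cP$ be continuous. Then
\begin{equation}\label{eq:cont}
T\times\cH\to\cH,\quad(t,a)\mapsto a*w(t),\quad\text{is continuous.}
\end{equation}
To see this, note that $(t,x)\mapsto(t,x*w(t))$ is a homeomorphism of $T\times G$ covering a homeomorphism of $T\times Y$. It induces a homeomorphism of the \'etal\'e space of $R^q({\rm id}\times\pi)_!\Q$, and by base change that space is $T\times\cH$.

\begin{lemma}\label{lem:haus}
The space $\cH$ is Hausdorff.
\end{lemma}

\begin{proof}
It suffices to show that a local section $\tau$ near $y$, which vanishes at points $y_j\to y$, also vanishes at $y$. After passing to a subsequence, write $y_j=y*s(g_j)$ with $g_j\to g$. Then $y*s(g)=y$. By \eqref{eq:cont}, the map
\[
g'\mapsto\tau(y*s(g'))*s(g')^{-1}
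\]
is continuous near $g$. It takes values in the discrete stalk over $y$ and vanishes at the points $g_j$. So it vanishes at $g$, and $\tau(y)=0$.
\end{proof}

\subsection{The monodromy is finite}

\begin{lemma}\label{lem:sheets}
Each connected component of $G\times_Y\cH$ is the graph of a continuous $\cP$-equivariant map $\sigma:G\to\cH$ that lifts $\pi$. In particular, each component is a single $\cP$-orbit.
\end{lemma}

\begin{proof}
Let $M$ be the component of a point $(x,a)$. The projection $M\to G$ is a local homeomorphism. By Lemma \ref{lem:haus}, $M$ is a connected Hausdorff manifold, and we orient it by this projection. It is $\cP$-invariant, by \eqref{eq:cont} and path connectedness of $\cP$.

The map $\hat\Psi:G\to M$, $\hat\Psi(g)=(x,a)*s(g)$, is a continuous lift of the proper map $\Psi_x$. So it is proper, and it has a degree $r$. Fix $x'\in G$. The compact set $\Psi_x^{-1}(x')$ is the disjoint union of the relatively open sets $\hat\Psi^{-1}(p)$, where $p$ runs over the points of $M$ above $x'$. Only finitely many of them are nonempty. By additivity of the local degree,
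\[
1=\deg\Psi_x=\sum_pr.
\]
Hence exactly one point of $M$ lies above $x'$, and $M\to G$ is a homeomorphism.
\end{proof}

\begin{lemma}\label{lem:finite}
Every map $\sigma$ as in Lemma \ref{lem:sheets} has compact image.
\end{lemma}

\begin{proof}
We show that $\Gamma_\sigma=\{\gamma\in\Gamma:\sigma\circ\gamma=\sigma\}$ has finite index in $\Gamma$. The map $\sigma\circ\gamma$ is also $\cP$-equivariant. So $\gamma\in\Gamma_\sigma$ as soon as $\sigma\circ\gamma$ and $\sigma$ agree at one point.

Fix $x_0\in G$, and let $\tilde K$ be the fiber of $\pi$ through $x_0$. On $\tilde K$ the map $\sigma$ takes values in one stalk, so it is locally constant there. It is therefore constant on $N$-orbits, which are path connected. Let $O$ be a bounded open neighborhood of $x_0$ in $\tilde K$ on which $\sigma$ is constant. The set $\Gamma\backslash\tilde K$ is compact and $N$-minimal. So there are $u_1,\dots,u_l\in N$ such that every $x\in\tilde K$ satisfies $x*u_i\in\gamma O$ for some $i$ and some $\gamma\in\Gamma$.

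If moreover $x\in x_0*N$, then the $N$-orbit of $\gamma^{-1}x_0$ meets $O$. Thus $\sigma(\gamma^{-1}x_0)=\sigma(x_0)$, and $\gamma\in\Gamma_\sigma$. This shows that $x_0*N$ lies within bounded distance of $\Gamma_\sigma x_0$.

A subgroup of infinite index in a finitely generated nilpotent group has image of infinite index in the abelianization. So if $\Gamma_\sigma$ had infinite index, there would be a nonzero homomorphism $\ell:G\to\R$ with $\ell(\Gamma)\subset\Z$ and $\ell(\Gamma_\sigma)=0$. It would be bounded on $x_0*N$. Since $G^0\subset[G,G]$, we have
\[
\ell(x_0*u)=\ell(x_0)+\ell(\Pi(u))+O(1).
\]
So $\ell$ would be bounded, and hence zero, on the group $\Pi(N)$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}]
Choose $\sigma$ passing through a nonzero element of $\cH$, and put $E=\sigma(G)$. This is a compact $\cP$-invariant subset of $\cH$. Consider the base change
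\[
\pi_E:G\times_YE\to E.
\]
The sheaves $R^j(\pi_E)_!\Q$ vanish for $j<q$. For $j=q$ we get the pullback of $\cH$ to $E$, and the inclusion $E\subset\cH$ is a nonzero global section of it. Since $E$ is compact, the Leray spectral sequence gives $H_c^q(G\times_YE)\ne0$.

On the other hand, $G\times_YE$ is a $\cP$-invariant subset of $G\times_Y\cH$. By Lemma \ref{lem:sheets} it is a disjoint union of copies of the Euclidean space $G$. Therefore $q=\dim G$.

For a nonempty open set $U\subset G$, the map $H_c^q(U)\to H_c^q(G)$ is onto, and so $H_c^q(G\setminus U)=0$. The fibers of $\pi$ have $H^q_c\neq0$, so each of them is all of $G$.
\end{proof}

\section{Neutral subgroups in the center direction}\label{sec:neutral}

From now on $\rho$ is higher rank. For $\chi\in\Delta$, let $\cP_\chi\le\cP$ be the subgroup generated by $G^\chi$ and $G^{-\chi}$. Let $N_\chi$ be the subgroup generated by the elements
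\begin{equation}\label{eq:gens}
w^{-1}vw,\qquad w\in\cP_\chi,\quad v\in G^\eta,\quad\eta\in\Delta\setminus\{\pm\chi\}.
\end{equation}
It is path connected. It is normal, because it is normalized by $\cP_\chi$ and contains the other generators of $\cP$. By Lemma \ref{lem:HR} and Theorem \ref{thm:green}, $N_\chi$ acts minimally on $X$.

\subsection{Transitivity along a wall}

\begin{lemma}\label{lem:Lie}
Suppose that $\alpha$ preserves a probability measure $\mu$ for which $(\supp\mu)*\cP_\chi$ is dense in $X$. Then $\cP_\chi$ is a Lie group.
\end{lemma}

\begin{proof}
The wall $\ker\chi$ need not contain nonzero integer points, so we work near it. For a relatively compact neighborhood $U$ of the identity in ${\rm GL}(\g^\chi\oplus\g^{-\chi})$, let $\Lambda_U$ be the set of $n\in\Z^k$ such that the restriction of $\rho^n$ lies in $U$. Fix $w\in\cP_\chi$, and write it as a word in $G^{\pm\chi}$. We see that the elements $\rho^n(w)$, $n\in\Lambda_U$, lie in a compact set, and that they are close to $w$ when $U$ is small.

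\smallskip
\emph{Recurrence.} Let $O\subset X$ be open and nonempty, $\eta\in\Delta\setminus\{\pm\chi\}$ and $\varepsilon>0$. We claim that there is $n\in\Lambda_U$ with
\begin{equation}\label{eq:rec}
\|\rho^n|_{\g^\eta}\|<\varepsilon,\qquad\alpha^nO\cap O\ne\emptyset.
\end{equation}
Choose an open set $O_0$ of positive measure and $w\in\cP_\chi$ such that $\overline{O_0}*w\subset O$. Shrink $U$ so that $O_0*\rho^n(w)\subset O$ for all $n\in\Lambda_U$. There is a ray in $\ker\chi$ on which $\eta$ is negative. Take $n_i\in\Z^k$ going to infinity at bounded distance from this ray. By \eqref{eq:weights}, a subsequence of $\rho^{n_i}$ converges in ${\rm GL}(\g^\chi\oplus\g^{-\chi})$. After passing to a further subsequence, every difference $n=n_j-n_i$ with $j>i$ lies in $\Lambda_U$ and satisfies the first condition in \eqref{eq:rec}. Two of the sets $\alpha^{n_i}O_0$ must meet. So for one such difference there is $p\in O_0$ with $\alpha^np\in O_0$. Then both $p*w$ and $\alpha^n(p*w)=\alpha^n(p)*\rho^n(w)$ lie in $O$.

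\smallskip
\emph{Transitivity.} Fix $x\in X$. Let $J$ be the set of $y\in X$ with the following property: for all open $O\ni x$ and $O'\ni y$, and all $U$, some $n\in\Lambda_U$ satisfies $\alpha^nO\cap O'\ne\emptyset$. The set $J$ is closed and contains $x$. We show that it is $N_\chi$-invariant.

Let $y\in J$, and let $u=w^{-1}vw$ be as in \eqref{eq:gens}. Let $O\ni x$, $O'\ni y*u$ and $U$ be given. Choose an open $O''\ni y*u$ with closure in $O'$, and choose $U'$ with $U'U'\subset U$. Since $y\in J$, there is $n'\in\Lambda_{U'}$ such that
\[
O_1=\big((\alpha^{n'}O)*u\big)\cap O''
\]
is nonempty. Apply \eqref{eq:rec} to $O_1$ and $U'$. We get $n\in\Lambda_{U'}$ and $p\in O_1$ with $\alpha^np\in O_1$. If $\varepsilon$ is small, then $\rho^n(u)$ is as close to the identity as we wish. Hence
\[
\alpha^n(p*u^{-1})=\alpha^n(p)*\rho^n(u)^{-1}\in O'.
\]
Since $p*u^{-1}\in\alpha^{n'}O$ and $n+n'\in\Lambda_U$, this proves that $y*u\in J$. By minimality of $N_\chi$ we get $J=X$.

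This holds for every $x$. So by Baire's theorem there is $x_0\in X$ such that $\{\alpha^nx_0:n\in\Lambda_U\}$ is dense for every $U$.

\smallskip
\emph{The stabilizer.} Lift $x_0$ to $G$, and suppose that $w\in\cP_\chi$ fixes it. Let $y\in G$. There are $n_j$ and lifts $A_j$ of $\alpha^{n_j}$ such that $A_jx_0\to y$ and $\rho^{n_j}(w)\to w$. By \eqref{eq:P}, $\rho^{n_j}(w)$ fixes $A_jx_0$. So $w$ fixes $y$, and therefore acts trivially on $G$. It follows that $w\mapsto(x_0*w,\Pi(w))$ is a continuous injection of $\cP_\chi$ into $G\times G$. Now apply Theorem \ref{thm:GP}.
\end{proof}

\subsection{Neutral admissible curves}

Suppose that $S\le\cP$ is generated by some of the groups $G^\eta$ and is a Lie group. Its Lie algebra $\s$ is then generated by the corresponding $\g^\eta$. So $\rho$ acts semisimply on $\s$, and there is a decomposition $\s=\bigoplus\s^\lambda$ with the properties \eqref{eq:weights}. The derivative $d\Pi$ maps $\s^\lambda$ into $\g^\lambda$. When $S=\cP_\chi$ we write $\s_\chi$ for $\s$. Note that $\rho$ acts on $\s_\chi^0$ by isometries.

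\begin{lemma}\label{lem:neutral}
Suppose that $\cP_\chi$ is a Lie group. Let $\lambda\in\chi$, $a\in\g^\lambda$ and $b\in\g^{-\lambda}$. Then there is an admissible curve for $z=[a,b]$ with values in $\exp\s_\chi^0$.
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the radical of $\s=\s_\chi$. The algebra $d\Pi(\s)/d\Pi(\mathfrak r)$ is both semisimple and nilpotent, so it is zero. Since $\mathfrak r$ is $\rho$-invariant, we can choose $a'\in\mathfrak r\cap\s^\lambda$ and $b'\in\mathfrak r\cap\s^{-\lambda}$ that map to $a$ and $b$.

The operators ${\rm ad}\,a'$ and ${\rm ad}\,b'$ shift weights, so they are nilpotent. The ad-nilpotent elements of a solvable Lie algebra form its nilradical. Hence $a'$ and $b'$ generate a nilpotent algebra $\mathfrak m$, graded by the integer multiples of $\lambda$. Write $\mathfrak m=\mathfrak m^+\oplus\mathfrak m^0\oplus\mathfrak m^-$ according to the sign of the multiple. By Section \ref{sec:exp},
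\[
[\exp(ta'),\exp b']=\exp\xi^+(t)\,\exp\xi^0(t)\,\exp\xi^-(t)
\]
for polynomial curves $\xi^\pm$ in $\mathfrak m^\pm$ and $\xi^0$ in $\mathfrak m^0$ that vanish at $t=0$. Put $\zeta(t)=\exp\xi^0(t)$.

The left side projects to $\exp(tz)$. The factors on the right project into $G^\chi$, $G^0$ and $G^{-\chi}$. So uniqueness in \eqref{eq:coords} gives $\Pi(\zeta(t))=\exp(tz)$. The formula also expresses $\zeta(t)$ as a product of six elements of $\exp\mathfrak m^+\cup\exp\mathfrak m^-$ of polynomial size. Each of $\mathfrak m^\pm$ is contracted by $L$ or by $L^{-1}$, so the proof of \eqref{eq:log} applies to these six elements. Hence $\delta(\zeta(t))\le C\log(2+|t|)$.
\end{proof}

\subsection{Existence of an invariant measure}

We can now prove the last part of Theorem \ref{A}.

\begin{lemma}\label{lem:measure}
Condition (iii) holds if $f$ preserves a volume form, or if $\g^0\subset[\g^\chi,\g^{-\chi}]$ for some $\chi\in\Delta$.
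\end{lemma}

\begin{proof}
Suppose that $f$ preserves a volume form. By Theorem \ref{thm:acc} it is accessible, so it is topologically transitive \cite{Br}. The Jacobian of $\alpha^n$ is a continuous $f$-invariant function. So it is constant, and $\alpha^n$ preserves the volume.

Now suppose that $\g^0\subset[\g^\chi,\g^{-\chi}]$. Let $T$ be the closure of the image of $G^0$ in the torus $Z(G)/(\Gamma\cap Z(G))$. The map $h$ induces a semiconjugacy from $\alpha$ onto an affine action on the nilmanifold $X/T$. By averaging we find an $\alpha$-invariant probability measure $\mu$ that projects to Haar measure. Then $h(\supp\mu)$ meets every $T$-orbit, so $h(\supp\mu)G^0$ is dense in $X$. Thus $\Phi$ maps the lift of $\supp\mu$ onto a dense subset of $\bar G$. Since $\Phi$ is open, the union of the $\Phi$-fibers through this lift is dense in $G$.

We may choose $z_1,\dots,z_{m_0}$ so that the curves \eqref{eq:comm} lie in $\cP_\chi$. By \eqref{eq:fiber}, the set $(\supp\mu)*\cP_\chi$ is then dense. So $\cP_\chi$ is a Lie group by Lemma \ref{lem:Lie}. Let $\nu$ be the standard Gaussian measure on $\s_\chi^0$, which is $\rho$-invariant. The measure
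\[
\int\mu*\big(\exp\xi_1\cdots\exp\xi_{m_0}\big)\,d\nu(\xi_1)\cdots d\nu(\xi_{m_0})
\]
is $\alpha$-invariant by \eqref{eq:P}. It has full support by \eqref{eq:fiber}, applied to the curves of Lemma \ref{lem:neutral}.
\end{proof}

\section{The homogeneous structure}\label{sec:alg}

Assume all hypotheses of Theorem \ref{A}, and let $\mu$ be the measure in (iii). By Lemma \ref{lem:Lie}, every $\cP_\chi$ is a Lie group. Let $\mathcal Z\le\cP$ be generated by the sets $\exp\s_\chi^0$, $\chi\in\Delta$. Apply Lemma \ref{lem:degree}, using the curves of Lemma \ref{lem:neutral} for $i\le m_0$. We obtain
\begin{equation}\label{eq:Z}
\Phi^{-1}(\Phi(x))=x*\mathcal Z\qquad(x\in G).
\end{equation}

\subsection{Relations in the path group}

The next lemma takes the place of any assumption on center exponents.

\begin{lemma}\label{lem:contract}
Let $w\in\cP$ satisfy $\Pi(w)\in G^0$. If $\rho^{jn}(w)\to1$ as $j\to\infty$ for some $n\in\Z^k$, then $w=1$.
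\end{lemma}

\begin{proof}
Since $\rho^n$ is an isometry of $\g^0$, we have $\Pi(w)=e$. Let $R$ be the isometry that $\rho^n$ induces on $\bigoplus_\chi\s_\chi^0$. Apply Poincar\'e recurrence to the product of $\alpha^n$ with the translation by $R$ on the compact group $\overline{\langle R\rangle}$. Since $\mu$ has full support, we get a dense set of $x\in G$ with the following property. There are $j_i\to\infty$ and lifts $A_i$ of $\alpha^{j_in}$ such that $A_ix\to x$ and $R^{j_i}\to{\rm id}$.

Fix such an $x$. By \eqref{eq:Z}, $x*w=x*z$ for some $z\in\mathcal Z$. Hence
\[
(A_ix)*\rho^{j_in}(w)=(A_ix)*\rho^{j_in}(z).
\]
The left side tends to $x$. The right side tends to $x*z=x*w$. So $w$ fixes a dense set of points.
\end{proof}

For $\chi,\eta\in\Delta$, let $S_{\chi,\eta}\le\cP$ be generated by the $G^\theta$, where $\theta\in\Delta$ lies in the convex cone spanned by $\chi$ and $\eta$. In particular $S_{\chi,-\chi}=\cP_\chi$.

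\begin{lemma}\label{lem:pair}
If $w\in S_{\chi,\eta}$ and $\Pi(w)\in G^c$, then $w$ is central in $\cP$.
\end{lemma}

\begin{proof}
We first show that $S=S_{\chi,\eta}$ is a Lie group. This is known when $\eta=-\chi$. Otherwise there is $n\in\Z^k$ at which both $\chi$ and $\eta$ are negative. Then $\rho^{jn}$ contracts every element of $S$ to the identity. By Lemma \ref{lem:contract}, $\Pi$ is injective on $S$, and Theorem \ref{thm:GP} applies.

The image of $S$ in $G/G^c$ is a connected subgroup of a simply connected nilpotent group, so it is simply connected. The kernel of $S\to G/G^c$ is therefore connected. Its Lie algebra is $\rho$-invariant. So it suffices to show that $\exp\xi$ is central whenever $\xi\in\s^\lambda$ and $d\Pi(\xi)\in\g^c$.

If $\lambda(n_0)\ne0$, then $d\Pi(\xi)=0$, and $\exp\xi$ is contracted by $L$ or by $L^{-1}$. So $\exp\xi=1$ by Lemma \ref{lem:contract}. If $\lambda(n_0)=0$, then the elements $L^j(\exp\xi)$, $j\in\Z$, stay in a compact set. For $v\in G^\theta$ with $\theta\in\Delta$, the commutator $[\exp\xi,v]$ is then contracted by $L$ or by $L^{-1}$. It lies in $\ker\Pi$, because $G^c$ is central. By Lemma \ref{lem:contract} it is trivial.
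\end{proof}

\begin{lemma}\label{lem:nilp}
The group $\cP$ is nilpotent, and $\Pi^{-1}(G^c)$ is central in it.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the group of central elements of $\cP$ that lie in $\Pi^{-1}(G^c)$. Let $\cP^{j}$ be generated by $\mathcal C$ and the groups $G^\chi\cap G^{(j)}$, $\chi\in\Delta$. Then $\cP^1=\cP$, and $\cP^j=\mathcal C$ for large $j$.

Let $u\in G^\eta$ and $v\in G^\chi\cap G^{(j)}$. The logarithm of $\Pi([u,v])$ lies in $\g^{(j+1)}$, and its weights lie in the cone spanned by $\chi$ and $\eta$. So
\[
\Pi([u,v])=\Big(\prod_\theta v_\theta\Big)c,\qquad v_\theta\in G^\theta\cap G^{(j+1)},\quad c\in G^c,
\]
where $\theta\in\Delta$ runs over that cone. By Lemma \ref{lem:pair}, $(\prod v_\theta)^{-1}[u,v]\in\mathcal C$. Thus $[u,v]\in\cP^{j+1}$. By descending induction, each $\cP^j$ is normal and $[\cP,\cP^j]\subset\cP^{j+1}$. In particular $\cP$ is nilpotent.

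Now let $w\in\cP^j$ satisfy $\Pi(w)\in G^c$. Since $\cP^j/\cP^{j+1}$ is abelian, we have $w\in(\prod_\chi v_\chi)\cP^{j+1}$ with $v_\chi\in G^\chi\cap G^{(j)}$. Applying $\Pi$ gives $\sum_\chi\log v_\chi\in\g^{(j+1)}+\g^c$. Comparing weights, we find that each $v_\chi$ lies in $G^{(j+1)}$. So $w\in\cP^{j+1}$, and by induction $w\in\mathcal C$.
\end{proof}

\subsection{The conjugacy}

\begin{theorem}\label{thm:conj}
The action $\alpha$ is bi-H\"older conjugate to an affine action with linear part $\rho$.
\end{theorem}

\begin{proof}
Let $\cP_0$ be the image of $\cP$ in the homeomorphism group of $G$. Suppose that $w\in\cP$ fixes a point of $G$. Then $\Pi(w)\in G^0$ by \eqref{eq:P}, so $w$ is central by Lemma \ref{lem:nilp}. Since $\cP$ is transitive, $w$ fixes every point. Hence $\cP_0$ acts simply transitively on $G$.

Fix $x_0\in G$. By Theorem \ref{thm:GP}, applied to the orbit map $w\mapsto x_0*w$, the group $\cP_0$ is a Lie group. The orbit map of a continuous simply transitive action of a connected Lie group on a manifold is a homeomorphism. So $\cP_0$ is a simply connected nilpotent Lie group.

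Define $\iota:\Gamma\to\cP_0$ by $\gamma x_0=x_0*\iota(\gamma)$. Since $\Gamma$ commutes with $\cP_0$, the map $\iota$ is an isomorphism onto a cocompact lattice. By Mal'cev rigidity \cite[Chapter II]{Ra}, it extends to an isomorphism $\iota:G\to\cP_0$. The homeomorphism
\[
\psi(g)=x_0*\iota(g)
\]
commutes with $\Gamma$, so it descends to $X$. By \eqref{eq:P}, the map $\psi^{-1}\tilde\alpha^n\psi$ has the form $g\mapsto g_nA_n(g)$ with $g_n\in G$ and $A_n\in{\rm Aut}(G)$. The automorphism $g\mapsto g_nA_n(g)g_n^{-1}$ agrees with $\rho^n$ on $\Gamma$, and hence everywhere. Therefore $\psi^{-1}\tilde\alpha^n\psi(g)=\rho^n(g)g_n$.

It remains to prove the H\"older estimates. Write $x\cdot g=x*\iota(g)$. The Lie algebras of the images of the $G^\chi$ generate the Lie algebra of $\cP_0$. By the ball-box theorem \cite[Chapter 2]{Mo}, there is $\kappa>0$ such that each $\iota(g)$ with $|g|\le1$ is a product of boundedly many elements of the $G^\chi$ of size $O(|g|^\kappa)$. So Lemma \ref{lem:flows} gives $\theta>0$ with
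\[
d(x,x\cdot g)\le C|g|^\theta,\qquad d(x\cdot g,x'\cdot g)\le Cd(x,x')^\theta
\]
for $|g|\le1$ and $d(x,x')\le1$. The first bound says that $\psi$ is H\"older.

For the inverse, let $g\ne e$ be small and put $j=\lfloor1/|g|\rfloor$. Then $1/2\le|g^j|\le1$. Since the action is free and $X$ is compact, $d(x,x\cdot g^j)\ge c$ for a uniform $c>0$. The second bound gives
\[
c\le\sum_{i=0}^{j-1}d\big(x\cdot g^i,(x\cdot g)\cdot g^i\big)\le Cj\,d(x,x\cdot g)^\theta.
\]
So $|g|\le C'd(x,x\cdot g)^\theta$, and $\psi^{-1}$ is H\"older.
\end{proof}

\section{Proof of main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{A}]
Theorem \ref{thm:conj} gives a bi-H\"older conjugacy to a higher rank affine action $\alpha_0$. The center of $\alpha_0^{n_0}$ has dimension $\dim\g^c=\dim E^c$. By Theorem \ref{thm:acc}, $f$ is accessible.

We check, as in \cite[\S8.1]{S}, that $f$ is absolutely partially hyperbolic. For any ergodic $f$-invariant measure, the conjugacy maps Pesin stable manifolds injectively into stable leaves of $\alpha_0^{n_0}$. These leaves have dimension $\dim E^s$, so no exponent on $E^c$ is negative. In the same way none is positive. By \cite{Sc}, $Df^{\pm j}|_{E^c}$ grows uniformly subexponentially, which gives absolute partial hyperbolicity.

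Theorem \ref{thm:reg} now shows that the conjugacy is a $C^\infty$ diffeomorphism. The assertions about (iii) are Lemma \ref{lem:measure}. For the case $\dim\g^0\le1$, recall that $\g^0$ is the sum of the spaces $[\g^\lambda,\g^{-\lambda}]$ with $\lambda(n_0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\bar L\in{\rm GL}(d,\Z)$ be the map induced by $L$ on the base torus. By irreducibility, the image of $Z^\infty(f)$ in ${\rm GL}(d,\Z)$ is a group of units of the number field $K=\Q[\bar L]$. Suppose that it is not virtually cyclic. Then there is $g\in Z^\infty(f)$ whose image is multiplicatively independent of $\bar L$. Let $A\in{\rm Aut}(X)={\rm Aut}(\Gamma)$ be homotopic to $g$.

Irreducibility also gives $Z(G)=[G,G]$, so ${\rm Inn}(\Gamma)\cong\Z^d$. Conjugation by $A$ preserves the coset ${\rm Inn}(\Gamma)L$ and permutes its ${\rm Inn}(\Gamma)$-conjugacy classes. These classes are indexed by the finite group $\Z^d/(I-\bar L)\Z^d$. So after replacing $g$ by a power, and changing $A$ by an inner automorphism, we may assume that $A$ commutes with $L$. Then $(L,A)$ is a linearization of the $\Z^2$-action generated by $(f,g)$.

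Both automorphisms preserve the splitting $\g=V\oplus[\g,\g]$, where $V$ is the hyperbolic subspace of $L$. They act on $V$ as elements of $K$, and $[\g,\g]$ is a quotient of $\bigwedge^2V$. So they are semisimple.

Let $\Lambda\le\Z^2$ have finite index. A nonzero $\Lambda$-invariant quotient of $\Q^d$ is a vector space over the subfield of $K$ generated by $\Lambda$. So $\Lambda$ acts faithfully on it, and the linearization is higher rank. Condition (i) holds with $\g^c=[\g,\g]$, and $f$ preserves a volume form. Theorem \ref{A} applies.
\end{proof}

\end{document}
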